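\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathbb K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pr}{\partial}
\newcommand{\oo}{\mathbf o}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Lie algebras of local Poisson brackets]{Lie algebras of local Poisson brackets: $r$-matrices, Dubrovin--Novikov brackets of arbitrary degree and classical $W$-algebras}
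\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondegenerate local Hamiltonian operator in one space variable is, near a generic jet, the pull-back of the Lie--Poisson structure of a current algebra, corrected by a closed local two-form. The underlying finite-dimensional metric Lie algebra is the kernel of the operator. It follows that every nondegenerate Poisson pencil has a Lax connection with an $r$-matrix bracket. The theory is applied to two classification problems. Homogeneous Dubrovin--Novikov brackets are determined in every degree, by a closed formula in terms of graded nilpotent metric Lie algebras. Every simple, freely generated classical $W$-algebra is shown to be a Drinfeld--Sokolov reduction.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The classical $r$-matrix formalism \cite{Sem,BS} produces local Poisson brackets from Lie algebras. Szablikowski \cite{Sz} showed that a Rota--Baxter version of it produces flat pencils of metrics and Frobenius manifolds. Such schemes say nothing about a bracket that was found in some other way. In this article we prove a converse: every nondegenerate local Poisson bracket comes from a finite-dimensional Lie algebra, which can be read off from the bracket.

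The idea is to study the kernel. Let $P$ be a Hamiltonian operator in the fields $u^1,\dots,u^n$. For fixed $u(x)$, the solutions of the linear differential equation $P\xi=0$ form a finite-dimensional space $\dd$. The formula
\begin{equation}\label{kerbr}
[\xi,\eta]=\frac{\delta}{\delta u}\int\eta\cdot P\xi\,dx,
\end{equation}
in which $\xi$ and $\eta$ are not varied, makes $\dd$ a Lie algebra. Lagrange's bilinear concomitant of $P$ is an invariant scalar product on it. We show that there are a derivation $\Delta$ of $\dd$, a $\dd$-valued differential function $A$ and a closed local two-form $S$ such that
\begin{equation}\label{inverse}
P^{-1}=A'^*\,(\pr+\Delta+\ad A)^{-1}A'+S .
\end{equation}
Here $A'$ is the Fr\'echet derivative of $A$. The operator in the middle defines the Lie--Poisson bracket of the current algebra of $\dd$. When $A$ is a linear embedding and $S=0$, formula \eqref{inverse} is Dirac's formula for a reduced bracket, as it occurs in the Drinfeld--Sokolov construction \cite{DS,BF}.

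The first application concerns the homogeneous brackets of degree $k$, introduced by Dubrovin and Novikov in 1984 \cite{DN2}. For $k=1$ they are flat metrics \cite{DN1}. The cases $k=2,3$ were described by Potemin, Doyle and Balandin \cite{Pot,Doy,BP}. They were later given a projective interpretation \cite{FPV,VV} and are still actively studied \cite{LOV,GGV}. For general $k$, the results known to us concern the flatness of certain connections formed from the coefficients \cite{Doy,CC}. We solve the problem for all $k$. In suitable coordinates every such bracket with invertible leading coefficient is
\[
P=(-1)^{k-1}\,\pr M_1^{-1}\pr M_2^{-1}\cdots\pr M_{k-1}^{-1}\pr ,
\]
where the matrices $M_j$ are affine functions of $u$, given by the adjoint action in a graded nilpotent metric Lie algebra.

The second application concerns classical $W$-algebras. Bowcock and Watts \cite{BW} attached to a $W$-algebra a finite-dimensional Lie algebra with an $\mathfrak{sl}_2$-subalgebra; see also \cite{FOT}. This ``vacuum preserving algebra'' is our $\dd$. Their construction restricts the possible weights, but it leaves open whether the Lie algebra determines the $W$-algebra. A conjectural classification, supported by computations with few generators, was put forward by De Sole, Kac and Wakimoto \cite{DKW}. We prove that the Lie algebra does determine the $W$-algebra when the central terms are nondegenerate, and that every simple $W$-algebra is a Drinfeld--Sokolov reduction.

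Several ingredients have precedents. Proposition~\ref{normal} is the local triviality of transitive Lie algebroids \cite{Mac}, proved by means of an Euler-like vector field as in \cite{BLM}. Poisson cohomology was computed for hydrodynamic brackets in \cite{Get,DMS}, for operators with field-independent coefficients in \cite{DK}, and for the affine and Virasoro algebras in \cite{BDK}. The argument of Section~\ref{sec:darboux} follows the pattern of \cite{Get,DK}. Darboux theorems for scalar operators of low order are in \cite{Ol2,Coo}. Theorem~\ref{pencil} is a field-theoretic counterpart of a theorem of Babelon and Viallet \cite{BV}.

Section~\ref{sec:pre} collects the facts about Hamiltonian operators that we use. In Section~\ref{sec:lie} we construct the Lie algebra, the connection and the scalar product. Section~\ref{sec:main} contains the main Theorem~\ref{main} and its consequences for Poisson cohomology and for pencils. In Section~\ref{sec:darboux} we show that the Lie bracket on the kernel is a complete invariant under formal Miura transformations. Sections~\ref{sec:hom} and~\ref{sec:W} treat homogeneous brackets and $W$-algebras.

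The results have the following limits. Degenerate operators and quantum $W$-algebras are not treated. The normal form of Section~\ref{sec:darboux} is formal in general, although the results of Sections~\ref{sec:main}, \ref{sec:hom} and~\ref{sec:W} are not. The classification of homogeneous brackets is a bijection with finite-dimensional algebraic data, not a finite list.

\section{Theory of local Poisson brackets}\label{sec:pre}

\subsection{Hamiltonian operators}
Let $\A$ be the algebra of germs of differential functions at a fixed jet $\oo$. They are smooth if the ground field $\K$ is $\mathbb R$ and holomorphic if $\K=\mathbb C$. The notation is explained in Appendix~\ref{app}.

A skew-adjoint $n\times n$ operator $P$ is \emph{Hamiltonian} if
\begin{equation}\label{jacobi}
\sum_{\rm cyclic}\int\xi\cdot(\pr_{P\zeta}P)\eta=0
\end{equation}
for all $\xi,\eta,\zeta$ independent of $u$. A skew-adjoint operator $S$ is a \emph{closed two-form} if $\sum_{\rm cyclic}\int X\cdot(\pr_ZS)Y=0$ for all $X,Y,Z$.

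Let $\B=\bigoplus_p\B^p$ be the exterior algebra over $\A$ in odd variables $\theta_{i,s}=\pr^s\theta_i$. Put $\Pi=\frac12\int\theta\cdot P\theta$. Let $Q$ be the odd derivation of $\B$ which commutes with $\pr$ and satisfies
\begin{equation}\label{Q}
Qu=P\theta,\qquad Q\theta=\frac{\delta\Pi}{\delta u}.
\end{equation}
We use the following standard facts \cite{Ol1,Get,LZ}.
\begin{itemize}
\item $P$ is Hamiltonian if and only if $Q^2=0$.
\item On $\B/\pr\B$ the operator $Q$ is the Schouten bracket with $\Pi$. Its cohomology is the Poisson cohomology $H^\bullet(P)$.
\item Up to sign, $Q\int Y\cdot\theta$ is the Lie derivative of $\Pi$ along the evolutionary field $Y$. If it vanishes, $Y$ extends to a derivation of $\B$ which preserves each $\B^p$ and commutes with $\pr$ and $Q$.
\end{itemize}

\subsection{Regular operators}

\begin{definition}\label{regdef}
An operator $P$ is regular at $\oo$ if the elements $\pr^s(P\theta)^i$, $s\ge0$, together with finitely many further elements $\chi^1,\dots,\chi^d$, form a basis of the $\A$-module $\B^1$.
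\end{definition}

An operator of order $k$ with invertible leading coefficient is regular: take for $\chi^a$ the variables $\theta_{i,s}$ with $s<k$. More generally, let $P$ have holomorphic coefficients on a connected domain, and let $\mathcal K$ be the field of fractions of the algebra of differential functions on that domain. We call $P$ \emph{nondegenerate} if its rows are linearly independent over $\mathcal K[\pr]$.

\begin{proposition}\label{generic}
A nondegenerate operator is regular at every jet outside a hypersurface.
\end{proposition}
\begin{proof}
By Euclid's algorithm there is an invertible matrix $U$ over $\mathcal K[\pr]$ such that $UP$ is triangular with monic diagonal entries, of orders $k_i$ say. Suppose that the finitely many denominators in $U$ and $U^{-1}$ do not vanish at $\oo$. Successive division shows that the $\pr^s(UP\theta)^i$ and the $\theta_{i,s}$ with $s<k_i$ form a basis of $\B^1$. The families $\pr^s(UP\theta)^i$ and $\pr^s(P\theta)^i$ are bases of the same submodule.
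\end{proof}

\subsection{Current algebras}
A \emph{metric Lie algebra} is a finite-dimensional Lie algebra $\dd$ with a nondegenerate invariant symmetric form $\langle\cdot,\cdot\rangle$. For a derivation $\Delta$ of $\dd$ and $A\in\A\otimes\dd$ we write
\begin{equation}\label{nabla}
\nabla=\pr+\Delta+\ad A .
\end{equation}
If $\Delta$ is skew-symmetric and the components of $A$ are taken as the fields, then $\nabla$ is the Lie--Poisson operator of a central extension of the current algebra of $\dd$.

\section{Construction of the Lie algebra}\label{sec:lie}

In this section $P$ is Hamiltonian and regular at $\oo$.

\subsection{Structure constants}
Let $y^\mu$ run over the jet coordinates $u^i_s-u^i_s(\oo)$. The elements $Qy^\mu$ are the $\pr^s(P\theta)^i$. Over $\A$ they generate a copy $\Omega$ of the algebra of differential forms on the jet space, and $Q$ acts on $\Omega$ as the exterior derivative. By regularity $\B=\Omega\otimes\Lambda[\chi^1,\dots,\chi^d]$.

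\begin{proposition}\label{normal}
The $\chi^a$ can be replaced by elements $c^a\in\B^1$ such that $\B=\Omega\otimes\Lambda[c^1,\dots,c^d]$ and
\begin{equation}\label{MC}
Qc=-\tfrac12[c,c].
\end{equation}
Here $c=(c^a)$ is regarded as an element of $\B^1\otimes\dd$, where $\dd=\K^d$ carries a Lie bracket with constant coefficients.
\end{proposition}
\begin{proof}
Let $\kappa$ be the odd $\A$-linear derivation with $\kappa(Qy^\mu)=y^\mu$ and $\kappa\chi^a=0$. The even derivation $N=Q\kappa+\kappa Q$ commutes with $Q$. On $\Omega$ it is the Lie derivative along $\mathcal E=\sum y^\mu\pr/\pr y^\mu$. Moreover
\[
N\chi=\kappa Q\chi=K\chi+m,
\]
where $K$ is a matrix of functions vanishing at $\oo$ and $m$ is a column of one-forms. Only finitely many $y^\mu$ occur in $K$ and $m$.

We look for $c=\Gamma\chi+\gamma$ with $Nc=0$, where $\Gamma$ is a matrix of functions with $\Gamma(\oo)=1$ and $\gamma$ is a column of one-forms. The conditions are
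\[
\mathcal E\Gamma=-\Gamma K,\qquad L_{\mathcal E}\gamma=-\Gamma m .
\]
Along the rays $t\mapsto ty$ the first is a linear differential equation with the nonsingular coefficient $K(ty)/t$, so it has a unique solution. The second has the unique solution $\gamma=-\int_0^1\rho_t^*(\Gamma m)\,dt/t$, where $\rho_t(y)=ty$.

In the new generators $N=L_{\mathcal E}\otimes1$, so $\ker N=\Lambda[c^1,\dots,c^d]$. Since $Q$ preserves $\ker N$, each $Qc^a$ is a quadratic form in $c$ with constant coefficients. The Jacobi identity is the equation $Q^2c=0$.
\end{proof}

We write $c=\sigma\theta$, where $\sigma$ is a $d\times n$ differential operator.

\subsection{The Lax connection}

\begin{lemma}\label{deriv}
Let $Y$ be a derivation of $\B$ which preserves each $\B^p$ and commutes with $Q$. There are a unique $B\in\A\otimes\dd$ with $B(\oo)=0$ and a unique derivation $\Delta_Y$ of $\dd$ such that
\[
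QB=Yc+\Delta_Yc+[B,c].
\]
\end{lemma}
\begin{proof}
Write $Yc=\alpha-Mc$, with $\alpha\in\Omega^1\otimes\dd$ and a matrix of functions $M$. By \eqref{MC} we have $QYc=-[Yc,c]$, that is
\[
Q\alpha-(QM)c+\tfrac12M[c,c]=-[\alpha,c]+[Mc,c].
\]
Compare the terms of degree $0$, $1$ and $2$ in $c$. They say that $\alpha$ is closed, that $QM=\ad\alpha$, and that the values of $M$ are derivations. Hence $\alpha=QB$ with $B(\oo)=0$, and $\Delta_Y=M-\ad B$ is a constant derivation.
\end{proof}

Apply the lemma to $Y=\pr$, and denote the resulting pair by $(A,\Delta)$. With $\nabla$ as in \eqref{nabla} we obtain $QA=\nabla c$. In operator form this reads
\begin{equation}\label{AP}
A'P=\nabla\sigma,\qquad PA'^*=-\sigma^*\nabla^*,
\end{equation}
the second identity being the adjoint of the first.

\subsection{Invariant scalar product}

\begin{lemma}\label{parallel}
Let $\beta\in\A\otimes\dd\otimes\dd$ satisfy $\nabla\beta=0$, where $\Delta+\ad A$ acts on both factors. Then $\beta$ is constant, and it is annihilated by $\ad\dd$ and by $\Delta$.
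\end{lemma}
\begin{proof}
On $\B\otimes\dd\otimes\dd$ we have $[\nabla,Q+\ad c]=\ad(\nabla c-QA)=0$. Thus $\nabla$ annihilates $Q\beta+(\ad c)\beta$. This element has degree one in $\theta$, so it vanishes by (F2) of Appendix~\ref{app}. Its two summands are independent, because $\B=\Omega\otimes\Lambda[c]$. So $\beta$ is constant and invariant, and then $\nabla\beta=0$ gives $\Delta\beta=0$.
\end{proof}

Dividing on the right by $\nabla^*$, define a matrix of functions $\beta$ and an operator $T$, both acting from $\dd^*$ to $\dd$, by
\begin{equation}\label{beta}
\sigma A'^*=\beta+T\nabla^* .
\end{equation}
Regularity gives a matrix of functions $\tau$ and an operator $R_0$ with
\begin{equation}\label{tau}
1=\tau\sigma+R_0P .
\end{equation}
Multiply \eqref{tau} on the right by $A'^*$ and use \eqref{AP} and \eqref{beta}. This gives
\begin{equation}\label{R}
A'^*=\tau\beta+R\nabla^*,\qquad R=\tau T-R_0\sigma^*.
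\end{equation}

\begin{proposition}\label{metric}
The operator $T$ is skew-adjoint. The tensor $\beta$ is constant, symmetric and nondegenerate, and it is annihilated by $\ad\dd$ and $\Delta$.
\end{proposition}
\begin{proof}
By \eqref{AP}, $\nabla\sigma A'^*=A'PA'^*=-A'\sigma^*\nabla^*$. Substituting \eqref{beta}, we get the operator identity
\[
\nabla\circ\beta=-(A'\sigma^*+\nabla T)\nabla^* .
\]
The left side has order at most one, and $\nabla^*$ has leading coefficient $-1$. Hence
\begin{equation}\label{beta2}
A'\sigma^*+\nabla T=\beta,\qquad \nabla\circ\beta+\beta\circ\nabla^*=0 .
\end{equation}
The second equality is the hypothesis of Lemma~\ref{parallel}, so $\beta$ is constant and invariant. The adjoint of \eqref{beta} is $A'\sigma^*=\beta^*+\nabla T^*$. Comparing it with \eqref{beta2} and using the uniqueness in (F1), we find $\beta^*=\beta$ and $T^*=-T$.

It remains to prove nondegeneracy. The adjoint of \eqref{R} is $A'=\beta\tau^*+\nabla R^*$, so \eqref{AP} gives
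\[
\nabla(\sigma-R^*P)=\beta\tau^*P .
\]
The image of $\beta$ is stable under $\Delta$ and $\ad\dd$, so $\nabla$ descends to $\dd/\operatorname{im}\beta$. By (F2), the element $c-R^*P\theta$ vanishes in this quotient. The $c^a$ are linearly independent modulo the $\pr^s(P\theta)^i$, so the quotient is zero.
\end{proof}

Thus $\beta^{-1}$ makes $\dd$ a metric Lie algebra, and $\Delta$ is skew-symmetric. Identifying $\dd^*$ with $\dd$, we have $\beta=1$ and $\nabla^*=-\nabla$.

\section{Construction of Hamiltonian operators}\label{sec:main}

\subsection{Bordered operators}
Let $\dd$ be any metric Lie algebra with a skew-symmetric derivation $\Delta$. Let $A\in\A\otimes\dd$, and let $S$ be a skew-adjoint $n\times n$ operator. Suppose that the skew-adjoint operator $\M$ below has an inverse $\N$ which is again a differential operator:
\begin{equation}\label{MN}
\M=\begin{pmatrix}\nabla&-A'\\ A'^*&S\end{pmatrix},\qquad
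\N=\M^{-1}=\begin{pmatrix}T&\sigma\\-\sigma^*&P\end{pmatrix}.
\end{equation}
Thus $X=P\xi$ is found by solving
\begin{equation}\label{system}
\nabla c=A'X,\qquad A'^*c+SX=\xi
\end{equation}
for $c$ and $X$. Eliminating $c$ gives \eqref{inverse}.

\begin{proposition}\label{border}
In this situation the following statements hold.
\begin{itemize}
\item[(i)] $P$ is regular, and the components of $c=\sigma\theta$ can be taken as the $\chi^a$.
\item[(ii)] $P$ is Hamiltonian if and only if $S$ is closed.
\item[(iii)] If $P$ is Hamiltonian, then $Qc=-\frac12[c,c]$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By \eqref{system}, the $\A$-span of the $c^a$ and the $\pr^s(P\theta)^i$ is stable under $\pr$ and contains $\theta$. So it is all of $\B^1$. Suppose that $\gamma\sigma+WP=0$, where $\gamma$ is a row of functions and $W$ a row of operators. Then $(\gamma,W)\N=(W_1,0)$ for some $W_1$, and so $(\gamma,W)=(W_1\nabla,-W_1A')$. Since $\gamma$ has order zero, $W_1=0$. This proves linear independence.

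(ii) Put $c_\xi=\sigma\xi$ and $X_\xi=P\xi$. From $\pr_Y\N=-\N(\pr_Y\M)\N$ and $\N^*=-\N$ we obtain
\begin{align*}
\int\xi\cdot(\pr_YP)\eta=\int\Big(&\langle c_\xi,[A'Y,c_\eta]\rangle-\langle c_\xi,A''(Y,X_\eta)\rangle\\
&+\langle c_\eta,A''(Y,X_\xi)\rangle+X_\xi\cdot(\pr_YS)X_\eta\Big).
\end{align*}
Set $Y=X_\zeta$, so that $A'Y=\nabla c_\zeta$, and sum cyclically. The first terms add up to the total derivative of $\langle c_\xi,[c_\zeta,c_\eta]\rangle$. The terms containing $A''$ cancel, because $A''$ is symmetric. Hence the left side of \eqref{jacobi} equals $\sum_{\rm cyclic}\int X_\xi\cdot(\pr_{X_\zeta}S)X_\eta$, and it vanishes if $S$ is closed.

Conversely, write $\sum_{\rm cyclic}\int X\cdot(\pr_ZS)Y=\int X\cdot W(Y,Z)$ with $W$ bidifferential. If $P$ is Hamiltonian, then $P\,W(P\eta,P\zeta)=0$ identically. By (i), $BP=0$ implies $B=0$, even when the coefficients of $B$ depend on auxiliary variables. Taking adjoints, $PB=0$ also implies $B=0$. Cancelling the three factors $P$ gives $W=0$.

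(iii) We have $QA=\nabla c$. Therefore $0=Q^2A=\nabla(Qc+\frac12[c,c])$, and (F2) applies.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{main}
An operator $P$ is Hamiltonian and regular at $\oo$ if and only if it is given by \eqref{MN} for some metric Lie algebra $\dd$, skew-symmetric derivation $\Delta$, element $A\in\A\otimes\dd$ and closed two-form $S$.

The metric Lie algebra is determined by $P$ and $\oo$. It is the space of jets at $\oo$ of solutions of $P\xi=0$, with the bracket \eqref{kerbr} and with the bilinear concomitant of $P$ as scalar product.
\end{theorem}
\begin{proof}
Sufficiency is Proposition~\ref{border}. For necessity take $\dd,\Delta,A,\sigma,T$ from Section~\ref{sec:lie}, and put $S=R_0+RA'$. By \eqref{AP} and \eqref{beta2},
\[
\nabla\sigma-A'P=0,\qquad \nabla T+A'\sigma^*=1 .
\]
By \eqref{R} we have $\tau=A'^*+R\nabla$, so \eqref{tau} and \eqref{AP} give
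\[
A'^*\sigma+SP=1 .
\]
Finally, by \eqref{beta} and \eqref{AP},
\[
(A'^*T-S\sigma^*)\nabla=A'^*-(A'^*\sigma+SP)A'^*=0,
\]
whence $A'^*T-S\sigma^*=0$. These four identities say that $\M\N=1$. Since $\N$ is skew-adjoint, also $\N(-\M^*)=1$. Therefore $\M=-\M^*$ is the two-sided inverse of $\N$, and $S$ is skew-adjoint. It is closed by Proposition~\ref{border}(ii).

Now consider any representation \eqref{MN} of $P$. By Proposition~\ref{border}, the quotient of $\B$ by the ideal generated by the $Qy^\mu$ and by the functions vanishing at $\oo$ is the Chevalley--Eilenberg complex of $\dd$. This quotient depends only on $P$ and $\oo$. Its part of degree one is dual to the space of jets of solutions, and \eqref{Q} gives the bracket \eqref{kerbr}. Integration by parts in \eqref{system} gives
\[
\xi\cdot P\eta+\eta\cdot P\xi=\pr\big(\langle\sigma\xi,\sigma\eta\rangle+\cdots\big),
\]
where each omitted term contains $P\xi$, $P\eta$ or one of their derivatives. So on solutions the concomitant is the scalar product of $\dd$.
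\end{proof}

\begin{example}
The two-form $S$ need not vanish. For $P=u_{xx}^{-1}\,\pr\,u_{xx}^{-1}$ one can take $\dd=\K$, $\Delta=0$, $A=-\frac12u_x^2$ and $S=u_x^2\pr+u_xu_{xx}$.
\end{example}

\begin{corollary}
For a regular Hamiltonian operator and $p\ge1$ there is an exact sequence
\[
H^p(\dd)\xrightarrow{\ \Delta\ }H^p(\dd)\longrightarrow H^p(P)\longrightarrow H^{p+1}(\dd)\xrightarrow{\ \Delta\ }H^{p+1}(\dd).
\]
In particular $H^p(P)$ is finite-dimensional.
\end{corollary}
\begin{proof}
By Proposition~\ref{normal} and the Poincar\'e lemma, $H^\bullet(\B,Q)=H^\bullet(\dd)$. Since $\pr c=QA-\Delta c-[A,c]$ and $A(\oo)=0$, the derivation $\pr$ acts on this cohomology as $\Delta$ does, up to sign. Now take the long exact sequence of $0\to\B/\K\xrightarrow{\pr}\B\to\B/\pr\B\to0$.
\end{proof}

\subsection{Poisson pencils}
Let $\K=\mathbb C$, and let $P_\la=P+\la\widetilde P$ be Hamiltonian for all $\la$ and nondegenerate for some $\la$. The proof of Proposition~\ref{generic} applies with $\la$ as a parameter. So at a generic point $(\oo,\la_0)$ the basis in Definition~\ref{regdef} can be chosen holomorphic in $\la$. Then so are the Lie bracket on $\dd=\mathbb C^d$ and the objects $\Delta_\la$, $A_\la$, $\sigma_\la$, $T_\la$, $\beta_\la$ of Section~\ref{sec:lie}. In this subsection we do not identify $\dd^*$ with $\dd$.

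\begin{theorem}\label{pencil}
For $\la,\mu$ near $\la_0$ the following statements hold.
\begin{itemize}
\item[(i)] The bracket of $A_\la$ with $A_\mu$ defined by $\widetilde P$ has the $r$-matrix form
\begin{equation}\label{rmat}
A'_\la\widetilde PA'^*_\mu=\nabla_\la\,r_{\la\mu}-r_{\mu\la}^*\nabla_\mu^*,
\end{equation}
where $r_{\la\mu}-\beta_\mu/(\la-\mu)$ is a differential operator holomorphic in $\la$ and $\mu$.
\item[(ii)] Every system $u_t=Y$ preserving $P$ and $\widetilde P$ has a zero-curvature representation. Namely, there are $B_\la\in\A\otimes\dd$ and a derivation $\Delta_{Y,\la}$ such that, by virtue of the system,
\[
[\pr_t+\Delta_{Y,\la}+\ad B_\la,\nabla_\la]=0,
\]
and $F_\la=\pr_tA_\la-\pr B_\la+\Delta_{Y,\la}A_\la-\Delta_\la B_\la+[B_\la,A_\la]$ does not depend on the fields.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Since $\widetilde P=(P_\la-P_\mu)/(\la-\mu)$, the identities \eqref{AP} give
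\[
(\la-\mu)A'_\la\widetilde PA'^*_\mu=\nabla_\la\sigma_\la A'^*_\mu+A'_\la\sigma_\mu^*\nabla_\mu^* .
\]
Put
\[
r_{\la\mu}=\frac{\sigma_\la A'^*_\mu-\frac12(T_\la+T_\mu)\nabla_\mu^*}{\la-\mu}.
\]
The terms containing $T$ cancel in \eqref{rmat}, because $T^*=-T$. By \eqref{beta}, the numerator equals $\beta_\mu$ at $\la=\mu$.

(ii) Omit $\la$. Extend $Y$ to $\B$, and take $B$ and $\Delta_Y$ from Lemma~\ref{deriv}. With $\nabla_t=Y+\Delta_Y+\ad B$ we have $QB=\nabla_tc$ and $QA=\nabla c$. Hence
\[
QF=\nabla_tQA-\nabla QB=[\nabla_t,\nabla]\,c,
\]
where $[\nabla_t,\nabla]=[\Delta_Y,\Delta]+\ad F$ is a matrix of functions. The left side lies in $\Omega^1\otimes\dd$ and the right side is a combination of the $c^a$. So both vanish.
\end{proof}

\begin{remark}
Formula \eqref{rmat} is the non-ultralocal $r$-matrix bracket in Maillet's form \cite{Mai}. In general $r_{\la\mu}$ depends on the fields, and we do not assert a Yang--Baxter equation for it. For a flat pencil of metrics $g_\la$, such as those constructed in \cite{Sz}, the algebra $\dd$ is abelian. The components of $A_\la$ are then flat coordinates of $g_\la$, and $r_{\la\mu}=g_\la(dA_\la,dA_\mu)/(\la-\mu)$.
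\end{remark}

\section{Construction of normal forms}\label{sec:darboux}

In this section we consider formal operators $P=P_0+P_1+P_2+\cdots$. The coefficients of $P_m$ are differential polynomials of \emph{order} $m$, by which we mean that each monomial has $m$ factors $u^i_s$. Taylor series at constant jets are of this kind. We assume that $\det P_0\ne0$ in $\K[\pr]$. A \emph{Miura transformation} is a substitution $u\mapsto u+Z_2+Z_3+\cdots$ with $Z_m$ of order $m$. The algebra $\B$ now has polynomial or formal coefficients.

\subsection{The constant term}
Let $Q_0$ be the differential of $P_0$, and put $X=P_0\theta$. Choose constant-coefficient elements $c^a$ representing a basis of the finite-dimensional space $\K[\pr]\theta/\K[\pr]X$. Then $\nabla_0c=R(\pr)X$, where $\nabla_0=\pr+\Delta$ with a constant matrix $\Delta$. Divide $R=\iota+\nabla_0R_1$ and replace $c$ by $c-R_1X$. Now $\nabla_0c=\iota X$ with a constant matrix $\iota$.

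Since $Q_0c=0$, the construction of Theorem~\ref{main} for $P_0$ gives $A=\iota u$, a scalar product on $\dd$ and an invertible operator $\M_0$ with constant coefficients. In particular
\begin{equation}\label{const}
\nabla_0c=\iota X,\qquad\theta=\iota^*c+S_0X,\qquad T_0\nabla_0+\sigma_0\iota^*=1 .
\end{equation}
On $\B=\Omega\otimes\Lambda[c]$ the differential $Q_0$ is the exterior derivative. By the Poincar\'e lemma, a $Q_0$-closed element is exact if its component in $\Lambda[c]$ vanishes.

Now let $P$ be Hamiltonian with constant term $P_0$. The differential ideal $I$ generated by $u$ and $X$ is stable under $Q$, because $Qu\equiv X$ modulo the $u^i_s$ and $Q^2u=0$. So $Q$ induces a differential $\bar Q$ on $\B/I=\Lambda[c]$, that is, a Lie bracket on $\dd$. This is the bracket \eqref{kerbr} on $\ker P_0$. Since $\bar Q$ commutes with $\pr$, the map $\Delta$ is a derivation.

Write $\Pi_1=\int u\cdot b$, where $b=\delta\Pi_1/\delta u$ depends on $\theta$ only. The Jacobi identity gives $Q_0(u\cdot b)=X\cdot b=\pr\Phi$ with $\Phi$ cubic in $\theta$. Let $\Phi_0$ be the component of $\Phi$ in $\Lambda[c]$.

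\begin{lemma}\label{cubic}
One has $\bar Qc=\grad\Phi_0$, the gradient being taken with respect to the scalar product of $\dd$. In particular the scalar product is invariant, and the Lie bracket and $\Phi_0$ determine each other.
\end{lemma}
\begin{proof}
Expand $\Phi=\Phi_0+\Phi_1+\cdots$ and $b=b_0+\cdots$ by the degree in $X$ and its derivatives. Let $\pr_0$ be the part of $\pr$ which preserves this degree. By \eqref{const}, the equation $X\cdot b=\pr\Phi$ gives
\[
\pr_0\Phi_0=0,\qquad X\cdot b_0=\langle\iota X,\grad\Phi_0\rangle+\pr_0\Phi_1 .
\]
If $\Phi_1$ were nonzero, $\pr_0\Phi_1$ would contain derivatives of $X$, which the other terms do not. So $b_0=\iota^*\grad\Phi_0$.

Modulo $I$ we have $\theta=\iota^*c$ and $Q\theta=b_0$. Therefore $\iota^*$ annihilates $\bar Qc-\grad\Phi_0$. So does $\nabla_0$ modulo $I$, because $\nabla_0c\in I$ and both $\Phi_0$ and the scalar product are $\Delta$-invariant. The last identity in \eqref{const} finishes the proof.
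\end{proof}

\subsection{The Darboux theorem}

\begin{theorem}\label{darboux}
Fix $P_0$ with $\det P_0\ne0$. The classes of Hamiltonian operators with constant term $P_0$, modulo Miura transformations, are in bijection with the Lie brackets on $\dd=\ker P_0$ for which the scalar product is invariant and $\Delta$ is a derivation. Each class contains the operator \eqref{MN} with
\[
A=\iota u,\qquad S=S_0 .
\]
In particular, $P$ is equivalent to $P_0$ if and only if $\dd$ is abelian.

Suppose that $u^i$ has weight $w_i$, $\pr$ has weight $1$, and $P^{ij}$ is homogeneous of weight $w_i+w_j-1$. Then the normal form and the transformation can be chosen homogeneous.
\end{theorem}
\begin{proof}
Given such a Lie bracket, the operator $\M$ differs from $\M_0$ by the block $\ad(\iota u)$, so a geometric series inverts it. The proofs of sufficiency in Proposition~\ref{border}(ii), and of (iii), apply to formal series; one uses (F2) on the terms of lowest order. They show that the resulting $P$ is Hamiltonian and has the given Lie bracket.

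A Miura transformation changes the density of $\Pi_1$ by some $Q_0z+\pr\psi$. It therefore changes $\Phi$ by $Q_0\psi$ and preserves $\Phi_0$. By Lemma~\ref{cubic} it preserves the Lie bracket.

Conversely, let two operators have the same Lie bracket and agree in orders less than $m$, where $m\ge1$. Let $\pi$ be a density for the difference of their bivectors in order $m$. The Jacobi identities give $Q_0\pi=\pr\Psi$, with $\Psi$ of order $m-1$, and (F2) gives $Q_0\Psi=0$. The component of $\Psi$ in $\Lambda[c]$ vanishes. For $m\ge2$ this is because $\Psi$ has positive order, and for $m=1$ it is Lemma~\ref{cubic}. Hence $\Psi=Q_0\psi$ with $\psi$ of order $m$.

Now $\pi-\pr\psi$ is closed and has positive order, so it equals $Q_0z$ with $z\in\B^1$ of order $m+1$. Write $\int z=\int Z\cdot\theta$. One of the transformations $u\mapsto u\pm Z$ makes the two operators agree in order $m$. The composition of these transformations converges formally.

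In the weighted case give $\theta_{i,s}$ the weight $1-w_i+s$, so that $Q$ has weight zero. Choose $c$ homogeneous and take homogeneous components at each step.
\end{proof}

\section{Dubrovin--Novikov brackets of arbitrary degree}\label{sec:hom}

\subsection{Classification}
Give $u^i_s$ the degree $s$ and $\pr$ the degree $1$. A \emph{Dubrovin--Novikov bracket of degree $k\ge1$} is a Hamiltonian operator
\[
P=g(u)\pr^k+\cdots
\]
which is homogeneous of degree $k$ and has $\det g\ne0$. Its coefficients are polynomial in the derivatives and smooth or holomorphic in $u$. These brackets are considered up to changes of the coordinates $u$.

\begin{definition}
A Lefschetz pair of degree $k$ and rank $n$ consists of
\begin{itemize}
\item a graded metric Lie algebra $\dd=\dd_1\oplus\dots\oplus\dd_k$ with $\dim\dd_j=n$, whose scalar product pairs $\dd_j$ with $\dd_{k+1-j}$;
\item a skew-symmetric derivation $\Delta$ which maps $\dd_j$ bijectively onto $\dd_{j+1}$ for $j<k$, and annihilates $\dd_k$.
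\end{itemize}
\end{definition}

For $u\in\dd_1$ put $M_j(u)=\Delta+\ad u:\dd_j\to\dd_{j+1}$, and identify $\dd_k$ with $\dd_1^*$.

\begin{theorem}\label{homthm}
For every Lefschetz pair, the formula
\begin{equation}\label{product}
P=(-1)^{k-1}\,\pr\,M_1(u)^{-1}\,\pr\,M_2(u)^{-1}\cdots\pr\,M_{k-1}(u)^{-1}\,\pr
\end{equation}
defines a Dubrovin--Novikov bracket of degree $k$ near $0\in\dd_1$. This gives a bijection between isomorphism classes of Lefschetz pairs of degree $k$ and rank $n$, and equivalence classes of germs of $n$-component Dubrovin--Novikov brackets of degree $k$.
\end{theorem}
\begin{proof}
Given a Lefschetz pair, take $A=u\in\dd_1$ and $S=0$. The system \eqref{system} becomes
\begin{equation}\label{chain}
c_k=\xi,\qquad M_jc_j=-\pr c_{j+1}\quad(j<k),\qquad X=\pr c_1 .
\end{equation}
It is solved by descending in $j$, also when inhomogeneous terms are added. So $\M$ is invertible and $P$ is given by \eqref{product}. It is Hamiltonian by Proposition~\ref{border}.

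Conversely, let $P$ be a bracket of degree $k$. Apply Section~\ref{sec:lie} at a constant jet $\oo$, with $\chi=(\theta_{i,s})_{s<k}$. Give $\theta_{i,s}$ the degree $s-k$, so that $Q$ has degree zero. The objects $c,A,\Delta,\beta,S$ are uniquely determined by $\chi$ and the coordinates, so they are homogeneous. Let $\dd_j$ be spanned by the basis vectors whose coefficient $c^a$ has degree $-j$. Then $\dd$ is graded, $\dim\dd_j=n$, and $\Delta$ has degree one. Moreover:
\begin{itemize}
\item the component $\sigma_j$ of $\sigma$ in $\dd_j$ has degree $k-j$;
\item the component of $A$ in $\dd_j$ has degree $1-j$;
\item the component of $\beta$ in $\dd_i\otimes\dd_j$ has degree $k+1-i-j$;
\item the operator $S$ has degree $-k$.
\end{itemize}
An operator of negative degree vanishes, and one of degree zero is a function of $u$. Hence $S=0$ and $A=A(u)\in\dd_1$. The constant tensor $\beta$ pairs $\dd_j$ with $\dd_{k+1-j}$.

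The identity $A'^*\sigma+SP=1$ now reads $A'^*\sigma_k=1$. So $A$ is a local diffeomorphism, and we take it as the new coordinate $u$. Then $A'P=\nabla\sigma$ gives $\pr\sigma_{j+1}=-M_j\sigma_j$ and $P=\pr\sigma_1$, with $\sigma_k=1$. Comparing leading coefficients and descending in $j$, we see that every $M_j$ is invertible. Thus $(\dd,\Delta)$ is a Lefschetz pair and $P$ has the form \eqref{product}.

Finally, the pair is intrinsic. By Theorem~\ref{main}, $\dd$ is the metric Lie algebra of solutions of $g(\oo)\pr^k\xi=0$. By \eqref{chain}, $\dd_j$ consists of the solutions homogeneous of degree $k-j$ in $x$, and $\Delta=-d/dx$.
\end{proof}

\begin{corollary}
Every Dubrovin--Novikov bracket of degree $k$ admits local coordinates in which its coefficients are rational and $g^{-1}$ is a polynomial of degree at most $k-1$. For $k\ge2$ it has the form $\pr\circ\widehat P\circ\pr$ in these coordinates, with $\widehat P$ a differential operator. It can be made constant by a change of coordinates if and only if $\dd$ is abelian.
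\end{corollary}

\subsection{Examples}

\begin{example}
For $k=1$ the algebra is abelian and $P$ is constant, which is the theorem of \cite{DN1}. For $k=2$ a Lefschetz pair is an arbitrary three-form on $\dd_1$ together with a nondegenerate two-form, as in \cite{Pot,Doy}. For $k=3$ it consists of a scalar product on $\dd_2$, a bijection $\Delta:\dd_1\to\dd_2$ and a bracket $\Lambda^2\dd_1\to\dd_2$. They are subject to
\[
\sum_{\rm cyclic\ in\ }{}_{a,b,c}\ \langle[a,b],(\Delta+\ad u)c\rangle=0\qquad(a,b,c,u\in\dd_1).
\]
These are the conditions of \cite{BP}.
\end{example}

\begin{example}
Let $\mathfrak g$ be a metric Lie algebra with an invertible skew-symmetric derivation $D$. One can take $\mathfrak g=\mathfrak n\ltimes\mathfrak n^*$, where $\mathfrak n$ is positively graded and $D$ is the grading operator. Then $\dd=\mathfrak g\otimes t\K[t]/(t^{k+1})$ and $\Delta=tD$ form a Lefschetz pair. Hence
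\[
\pr\,\big((D+\ad u)^{-1}\pr\big)^{k-1}
\]
is Hamiltonian for every $k$. If $k\ge2$ and $\mathfrak g$ is not abelian, it is not constant in any coordinates.
\end{example}

\begin{example}
Let $n=1$, so that $k$ is odd, and suppose $k\ge5$. Choose basis vectors $e_j\in\dd_j$ with $\Delta e_j=e_{j+1}$. Then $M_1=M_{k-1}=1$, by skew-symmetry.

The algebra $\K\Delta\ltimes(\dd/\dd_k)$ is naturally graded, filiform and of odd dimension. By Vergne's theorem \cite{Ver}, such an algebra has an abelian ideal of codimension one. So $M_j=1+au$ for $2\le j\le k-2$, with one constant $a$. Up to a constant factor and a change of coordinate, the only candidates are therefore
\[
\pr^k\qquad\text{and}\qquad\pr^2\,(u^{-1}\pr)^{k-3}\,\pr .
\]
The second operator appears in \cite{DKW}. It is Hamiltonian: its Lie algebra has the nonzero brackets $[e_1,e_j]=ae_{j+1}$ and $[e_j,e_{k-j}]=(-1)^jae_k$ for $2\le j\le k-2$.
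\end{example}

\section{Classical $W$-algebras}\label{sec:W}

\subsection{Drinfeld--Sokolov reductions}
Let $\K=\mathbb C$. Let the fields $u^i$ have weights $w_i\in\frac12\mathbb Z$ with $w_i\ge1$ and $w_1=2$. A \emph{classical $W$-algebra} is the algebra $V=\mathbb C[u^i_s]$ with a polynomial Hamiltonian operator $P$ such that $P^{ij}$ has weight $w_i+w_j-1$ and
\begin{equation}\label{primary}
P^{i1}=w_iu^i\pr+u^i_x+\delta^i_1\,\gamma\,\pr^3,\qquad\gamma\in\mathbb C .
\end{equation}
Thus $u^1$ is a Virasoro field and the other generators are primary.

The constant term of $P$ is $P_0^{ij}=C^{ij}\pr^{w_i+w_j-1}$. It is preserved by the linear flow with Hamiltonian $\int x^2u^1$, which gives $(w_i-w_j)C^{ij}=0$. We call $V$ \emph{nondegenerate} if $\det C\ne0$. We call it \emph{simple} if it has no proper nonzero differential Poisson ideal.

Let $\dd$ be a metric Lie algebra with an $\mathfrak{sl}_2$-triple $(e,h,f)$, and let $\dd^e$ be the centralizer of $e$. Denote by $W(\dd,f)$ the bracket \eqref{MN} with
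\[
\Delta=\ad f,\qquad A=u\in\dd^e,\qquad S=0 .
\]
It is the Dirac reduction of the current algebra to the slice $f+\dd^e$. For simple $\dd$ it is the usual Drinfeld--Sokolov $W$-algebra \cite{DS,BF,Din}.

\begin{lemma}\label{simple}
A simple classical $W$-algebra is nondegenerate.
\end{lemma}
\begin{proof}
The modes $a_{(m)}$, with $a\in V$ and $m\ge0$, span a graded Lie algebra $\mathfrak L$ of derivations of $V$, which contains $\pr$. Let $\epsilon:V\to\mathbb C$ be evaluation at $u=0$, and let $\mathfrak m$ be its kernel. By the Leibniz rule,
\[
J=\{v\in V:\ \epsilon(Dv)=0\ \text{ for all }D\in U(\mathfrak L)\}
\]
is a proper graded differential Poisson ideal.

Let $\mathfrak L_0$ be the subalgebra of those $D\in\mathfrak L$ with $\epsilon\circ D=0$. By the Poincar\'e--Birkhoff--Witt theorem, $V/J$ embeds into the graded dual of $\operatorname{Sym}(\mathfrak L/\mathfrak L_0)$. The map $D\mapsto\epsilon\circ D$ embeds $\mathfrak L/\mathfrak L_0$ into the graded dual of $\mathfrak m/\mathfrak m^2$.

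Suppose that $C$ is degenerate. A null vector gives a nonzero linear combination $v$ of generators of one weight such that $\epsilon(a_{(m)}v)=0$ for all $a$ and $m$. So the last embedding is not onto. Then $V/J$ has smaller dimension than $V$ in the weight of $v$, and $J\ne0$.
\end{proof}

\begin{theorem}\label{Wthm}
Every nondegenerate classical $W$-algebra, and in particular every simple one, is isomorphic to $W(\dd,f)$ as a graded differential Poisson algebra. Here $\dd=\ker P_0$ is a metric Lie algebra with an $\mathfrak{sl}_2$-triple, under which it is the sum of irreducible modules of dimensions $2w_i-1$. If no primary generator has weight $1$ or $2$, then $\dd$ is a simple Lie algebra.
\end{theorem}
\begin{proof}
The space $\dd=\ker P_0$ consists of the vectors $\eta$ whose component $\eta_i$ is a polynomial in $x$ of degree at most $2w_i-2$. In Section~\ref{sec:darboux} we can take $c=(\theta_{i,s})_{s\le2w_i-2}$. Then $\Delta=-d/dx$, and $\iota^*\eta=\eta(0)$ by \eqref{const}. In the identity $P_0^{-1}=\iota^*\nabla_0^{-1}\iota+S_0$ both $P_0^{-1}$ and $\nabla_0^{-1}$ have negative order, so $S_0=0$.

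Let $\xi\in\dd$ have only a first component, which we also denote by $\xi$. Formulas \eqref{kerbr} and \eqref{primary} give
\[
[\xi,\eta]_i=(w_i-1)\,\xi_x\eta_i-\xi\,\pr\eta_i .
\]
So these elements form a subalgebra $\mathfrak s\cong\mathfrak{sl}_2$, and the $i$-th components form an irreducible $\mathfrak s$-module of dimension $2w_i-1$. The element $f=1$ satisfies $\ad f=\Delta$. Complete it to a triple in which $e$ is proportional to $x^2$. Then
\[
[e,\dd]=\{\eta:\eta(0)=0\}=\ker\iota^*,
\]
so $\iota$ is an isomorphism onto $[e,\dd]^\perp=\dd^e$. Thus the normal form of Theorem~\ref{darboux} is $W(\dd,f)$. The transformation to this form is homogeneous. Since the weights are positive, it is polynomial and has a polynomial inverse.

Suppose now that no primary generator has weight $1$ or $2$. Then $\dd$ has no trivial $\mathfrak s$-submodule, so $[\mathfrak s,\dd]=\dd$. Hence the only ideal containing $\mathfrak s$ is $\dd$ itself. Also, $\mathfrak s$ is the only three-dimensional irreducible submodule. A proper ideal $\mathfrak i$ therefore has no such submodule, and so it is orthogonal to $\mathfrak s$. Then the ideal $\mathfrak i^\perp$ contains $\mathfrak s$, which forces $\mathfrak i=0$.
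\end{proof}

\begin{corollary}
Fix the weights $w_2,\dots,w_n$, none of them equal to $1$ or $2$. The simple classical $W$-algebras with these weights form finitely many families, each parametrized by the scale of the invariant form. Each family is given by a simple Lie algebra of dimension $\sum_i(2w_i-1)$ and a nilpotent orbit in it.
\end{corollary}

\subsection{Examples}

\begin{example}
Let $n=2$ and $w_2\ne1,2$. Then $\dd$ is simple and $\dim\dd^e=2$, so $\dd$ has rank two and $f$ is regular. Hence $w_2$ is $3$, $4$ or $6$, and the $W$-algebra is that of $A_2$, $B_2$ or $G_2$.
\end{example}

\begin{example}
For the weights $(2,4,6)$ we get $\dim\dd=21$ and $\dim\dd^e=3$. So there are exactly two families, the principal $W$-algebras of $B_3$ and $C_3$. The weights $(2,6,10)$ are the degrees of the polynomial Frobenius manifold of $H_3$. They would require a simple Lie algebra of dimension $33$, and none exists.
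\end{example}

\appendix

\section{Convention and notation}\label{app}

The coordinates on the jet space are $u^i_s$ with $s\ge0$, and $\pr=\sum u^i_{s+1}\,\pr/\pr u^i_s$. A differential function depends on finitely many of them. An operator is a matrix over $\A[\pr]$. Products of operators are compositions, and $B^*$ is the formal adjoint of $B$. The symbol $\int$ denotes the class modulo total derivatives.

For an evolutionary field with characteristic $Y$, the operator $\pr_YB$ is obtained by differentiating the coefficients of $B$ along $Y$. For a vector $A$ of differential functions, $A'Y=\pr_YA$. We put $A''(Y,Z)=(\pr_YA')Z$, which is symmetric in $Y$ and $Z$.

The modes of $a\in V$ in Section~\ref{sec:W} are defined by $\{a_\la v\}=\sum_m\frac{\la^m}{m!}\,a_{(m)}v$, where $\{\cdot_\la\cdot\}$ is the $\la$-bracket of $P$. They are derivations of $V$, and they satisfy $[a_{(m)},b_{(l)}]=\sum_j\binom mj(a_{(j)}b)_{(m+l-j)}$.

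Let $\nabla=\pm\pr+M$, where $M$ is a square matrix of functions. We use two elementary facts.
\begin{itemize}
\item[(F1)] Every operator of the appropriate size can be written uniquely as $B_0+B_1\nabla$, and uniquely as $B_0+\nabla B_1$, with $B_0$ of order zero.
\item[(F2)] For $p\ge1$, the operator $\nabla$ is injective on vectors with entries in $\B^p$. Indeed, let $s$ be the largest index such that $\phi$ depends on some $\theta_{i,s}$. Then the derivative of $\nabla\phi$ with respect to $\theta_{i,s+1}$ is $\pm\pr\phi/\pr\theta_{i,s}$.
\end{itemize}

\end{document}
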